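\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{question}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator*{\Lim}{Lim}

\begin{document}

\title[On the holomorphic extension of CR functions]{On the holomorphic extension of CR functions from real-algebraic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32V25, 32V10, 35F05, 03D35}

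\begin{abstract}
We consider the problem of characterizing the points of a real-analytic hypersurface at which all CR functions extend holomorphically to a full neighborhood (\emph{hypocomplexity}), or to a prescribed side. We show that, in high dimension, no criterion of finite order exists.

First, we construct a polynomial family of real-algebraic hypersurfaces $M_q\subset\C^{19}$, $|q|=1$, such that $M_q$ is hypocomplex at the origin if and only if $\inf_{j\geq1}|q^j-1|^{1/j}=0$. Local holomorphic extension can thus be governed by small divisors.

Second, we prove that hypocomplexity is algorithmically undecidable for polynomial hypersurfaces with rational coefficients.

The proofs are based on a lower envelope, analogous to the central manifold of Kossovskiy and Novelli, which we prescribe in advance and allow to be singular, and on a variant of Marson's external CR structure.
\end{abstract}

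\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the local holomorphic extension of CR functions. A real hypersurface $M\subset\C^N$ is \emph{hypocomplex} at $p\in M$ if every continuous CR function defined near $p$ coincides, near $p$, with the restriction of a holomorphic function. For real-analytic $M$, this means that all such solutions of the tangential Cauchy--Riemann equations are real-analytic at $p$. Extension phenomena have been studied since the work of Lewy \cite{Lewy}, and hypocomplexity is one of the basic notions in the theory of locally integrable structures (see Baouendi--Chang--Treves \cite{BCT}, Treves \cite{Treves}, and the survey of Merker--Porten \cite{MP}). The following problem has remained open.

\begin{question}\label{question}
Let $(M,p)$ be a germ of a real-analytic hypersurface. Find conditions on its defining function which are necessary and sufficient for $M$ to be hypocomplex at $p$, or for all CR functions to extend to a prescribed side of $M$.
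\end{question}

The word ``conditions'' needs a comment. Hypocomplexity can be restated in terms of the hulls of compact neighborhoods of $p$ \cite[Section III.5]{Treves}, but these hulls are as hard to find as the extensions themselves. What is sought is a test that can be applied to the defining function, as the Levi form or the type can.

Such tests exist in several cases. An indefinite Levi form implies hypocomplexity, and a definite one excludes it \cite{Lewy}. The pseudoconvex case was treated by Bedford and Forn\ae ss \cite{BF}. A real-analytic tube $\IM w=\phi(\IM z)$ with $d\phi(0)=0$ is hypocomplex at $0$ exactly when $\phi$ has no local extremum there (Baouendi--Treves \cite{BT1}). A locally integrable structure of corank one is hypocomplex exactly when its first integral is open at the point \cite[Section III.5]{Treves}. There is also a complete answer if the side is not prescribed.

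\begin{Thm}[Tr\'epreau \cite{Trepreau}]
Let $M$ be a smooth real hypersurface and $p\in M$. Every CR function near $p$ extends holomorphically to at least one side of $M$ if and only if $M$ contains no germ of a complex hypersurface through $p$.
\end{Thm}

For Question \ref{question} in general, the closest earlier results known to us are the sector and ray conditions of Baouendi--Treves \cite{BT2}, Forn\ae ss--Rea \cite{FR} and Baracco--Zaitsev--Zampieri \cite{BZZ}, and the weak pseudoconcavity conditions of \cite{AHNP,NP}. They are sufficient for extension, with converses for special classes. Our goal is to show that Question \ref{question} has no answer in terms of conditions of finite order, and no algorithmic answer, even for polynomial defining functions.

One step of the method parallels the paper \cite{KN} of Kossovskiy and Novelli. They regard a locally integrable structure of hypersurface type as a family of hypersurfaces with real parameters $t$. In the definite case they show that the structure is determined by its \emph{central manifold}, the locus where the defining function is critical in $t$. They also use Marson's \emph{external CR structure} \cite{Marson}, in which each parameter becomes part of a new complex variable. We use analogous constructions in the opposite direction. We begin with a central hypersurface that has edges, write it as the envelope of a smooth family, and turn the family into a single smooth hypersurface. The edges are then made to encode a system of functional equations.

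For a real polynomial $\phi$ on $\C^{N-1}$ with $\phi(0)=0$ and $d\phi(0)=0$, put
\[
M_\phi=\{(X,w)\in\C^{N-1}\times\C:\ \IM w=\phi(X)\}.
\]
Our first main result is the following.

\begin{Thm}\label{main1}
Let $N\geq19$. There is a family $\phi_q$, $q\in\C$, $|q|=1$, of such polynomials on $\C^{N-1}$, depending polynomially on $\RE q$ and $\IM q$, with the following property: $M_{\phi_q}$ is hypocomplex at $0$ if and only if
\begin{equation}\label{liouville}
\inf_{j\geq1}|q^j-1|^{1/j}=0.
\end{equation}
\end{Thm}

Small divisors are familiar in global hypoellipticity on tori \cite{GW}. Here they occur in a purely local problem for an embedded, minimal, real-algebraic hypersurface.

\begin{Cor}\label{nofinite}
Let $N\geq19$ and let $D$ be sufficiently large. In the space of polynomials $\phi$ as above of degree at most $D$, neither the set where $M_\phi$ is hypocomplex at $0$ nor its complement is a countable union of semialgebraic sets.
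\end{Cor}

Consequently, neither extension nor its failure can be characterized by a statement of the form ``for some $k$, the $k$-jet of $\phi$ lies in a semialgebraic set $S_k$''. Conditions on the Levi form, finite type and the sector property are all of this form. Thus the problem is algebraically unsolvable, as Arnold \cite{Arnold} showed the problem of Lyapunov stability to be. Our second main result excludes every other effective test.

\begin{Thm}\label{main2}
Let $N\geq175$. There is no algorithm which, given a polynomial $\phi$ as above on $\C^{N-1}=\R^{2N-2}$ with rational coefficients, decides whether $M_\phi$ is hypocomplex at $0$.
\end{Thm}

\begin{Rem}\label{variants}
For each hypersurface used in the proofs, either all holomorphic functions on the side $\IM w>\phi$ extend across $0$, or a complex hypersurface through $0$ avoids this side. By Proposition \ref{minorant} below, the three results therefore remain true if hypocomplexity is replaced by any of the following properties at $0$:
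\begin{itemize}
\item all CR functions extend to the side $\IM w<\phi$;
\item all holomorphic functions on the side $\IM w>\phi$ extend across $M_\phi$;
\item all continuous CR functions are smooth.
\end{itemize}
\end{Rem}

\begin{Rem}
We have not tried to minimize the dimensions. Our hypersurfaces contain complex curves, and the results say nothing about small $N$ or about hypersurfaces of finite D'Angelo type.
\end{Rem}

\section{Preliminaries}

\subsection{Plurisubharmonic functions}
We abbreviate ``plurisubharmonic'' to psh, and we allow the constant $-\infty$. A star denotes upper semicontinuous regularization. Besides the maximum principle and Hartogs' lemma, we need four standard facts (see \cite{Hormander,Ransford}).

\begin{enumerate}
\item[(P1)] Let $u_\lambda$, $\lambda>0$, be psh functions which, on each relatively compact open subset of a domain, are defined and uniformly bounded above for small $\lambda$. Then
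\[
\Lim_{\lambda\to0}u_\lambda:=\lim_{\delta\to0}\Big(\sup_{0<\lambda<\delta}u_\lambda\Big)^*
\]
is psh and is at least $\limsup_{\lambda\to0}u_\lambda$. If $u_\lambda\leq P+o(1)$ locally uniformly, with $P$ continuous, then $\Lim u_\lambda\leq P$.
\item[(P2)] A psh function on $\C^n$ which is bounded above is constant.
\item[(P3)] Let $g$ be subharmonic on $\C$. If $g(\lambda)\leq C(1+|\lambda|)$ in a quadrant and $g$ is bounded above on its sides, then $g$ is bounded above in the quadrant. If $g$ is bounded above in a half-plane or a strip, it does not exceed its supremum over the boundary there.
\item[(P4)] A subharmonic function on $\C$ which vanishes at $0$ and is positively homogeneous of degree one is finite and convex.
\end{enumerate}

\subsection{Extension and minorants}
Let $M=M_\phi$ and $M^+=\{\IM w>\phi(X)\}$.

\begin{Def}
We say that $M$ has \emph{property} (Ext) if, for every neighborhood $V$ of $0$, every holomorphic function on $M^+\cap V$ extends holomorphically across $0$. We say that $M$ has \emph{property} (Supp) if there is a holomorphic germ $f$ with $f(0)=0$ and $\RE f\leq\phi$ near $0$.
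\end{Def}

\begin{Prop}\label{minorant}
Suppose that the complex Hessian of $\phi$ at $0$ has a positive eigenvalue.
\begin{enumerate}
\item[(i)] If $M$ has property \textup{(Ext)}, it is hypocomplex at $0$.
\item[(ii)] If $M$ has property \textup{(Supp)}, then \textup{(Ext)} fails, and there is a continuous CR function which is not differentiable at $0$ and does not extend to the side $\IM w<\phi$. In particular, $M$ is not hypocomplex at $0$.
\item[(iii)] If \textup{(Ext)} fails, there are a constant $C\geq0$ and a psh function $u$ near $0\in\C^{N-1}$ such that $u(0)=0$ and $u\leq\phi+C\phi^2$.
\end{enumerate}
\end{Prop}

\begin{proof}
(i) By Lewy's theorem (see \cite{Boggess}), each continuous CR function is, near $0$, the continuous boundary value of a holomorphic function on $M^+$.

(ii) The function $g=-iw-f(X)$ has positive real part on $M^+$ and vanishes at $0$. Hence $1/g$ does not extend across $0$. The boundary value of $\sqrt g$ is a continuous CR function, and it equals $\sqrt{-is}$ at the point $(0,s)$. If it also extended continuously and holomorphically to the other side, it would be holomorphic near $0$, which it is not.

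(iii) This is Hartogs' argument. Let $F$ be holomorphic on $M^+\cap V$ and not extendable across $0$. Choose $\delta>0$ and a ball $U$ around $0$ such that $|\phi|<\delta/2$ on $U$ and $U\times\{|w-i\delta|<2\delta\}\subset V$. For $X\in U$, the expansion
\[
F=\sum_k F_k(X)(w-i\delta)^k
\]
converges for $|w-i\delta|<\delta-\phi(X)$. By Cauchy's estimates, the functions $\frac1k\log|F_k|$ are locally uniformly bounded above. So $h=(\limsup\frac1k\log|F_k|)^*$ is psh, and $h\leq-\log(\delta-\phi)$.

Suppose that $h(0)<-\log\delta$. By Hartogs' lemma the series then converges locally uniformly on $U'\times\{|w-i\delta|<\delta'\}$, for a smaller ball $U'$ and some $\delta'\in(\delta,2\delta)$. This set contains $0$ and meets $M^+$ in a connected set, so $F$ extends, a contradiction. Hence $h(0)=-\log\delta$. The function $u=\delta(h+\log\delta)$ vanishes at $0$ and satisfies
\[
u\leq-\delta\log(1-\phi/\delta)\leq\phi+\phi^2/\delta.\qedhere
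\]
\end{proof}

\subsection{The central manifold and the external structure}
A smooth real function $\psi(Z,t)$, with $Z$ complex and $t$ real, defines a locally integrable structure of hypersurface type with first integrals
\begin{equation}\label{structure}
Z,\qquad w=s+i\psi(Z,t).
\end{equation}
Its non-elliptic points form the set $\{\psi_t=0\}$. If the Hessian in $t$ is positive definite at such a point, Morse's lemma with parameters brings $\psi$ locally to the form $\psi_0(Z)+|t|^2$. The central manifold is then the hypersurface $\IM w=\psi_0(Z)=\min_t\psi(Z,t)$, the lower envelope of the family. For a definite Levi form, it determines the structure up to equivalence \cite[Sections 3 and 4]{KN}.

Marson's external structure \cite{Marson} is the CR hypersurface $\IM w=\psi(Z,\IM\tau)$, where $\tau$ is a new complex variable.

These constructions have analogues in the next two sections. The statements that we need about them are proved directly.

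\section{Structures with a singular central hypersurface}

Write $Z=(z,\xi)\in\C^n\times\C^{n'}$.

\begin{Def}
An \emph{obstacle} is a pair $(B,\rho)$, where $B$ is a real polynomial in $(Z,\bar Z)$ and $\rho$ is a polynomial map in $(Z,\bar Z)$ with values in a Euclidean space. Both are required to vanish on $\{\xi=0\}$.
\end{Def}

\begin{Exa}
Take $\psi=B+t+|\rho|^2/t$ in \eqref{structure}, with $t>0$. Where $\rho\neq0$, this function has a nondegenerate minimum at $t=|\rho|$. The central hypersurface is
\[
\IM w=B+2|\rho|.
\]
It has an edge over $\{\rho=0\}$, where the critical point escapes to $t=0$.
\end{Exa}

We need several edges at once. Given obstacles $(B_j,\rho_j)$, $1\leq j\leq J$, and parameters $t=(t_0,\dots,t_J)\in(0,\infty)^{J+1}$, put $T=t_1+\dots+t_J$ and
\begin{equation}\label{psi}
\psi(Z,t)=\sum_{j=1}^J t_j\Big(B_j+t_0+\frac{|\rho_j|^2}{t_0}\Big)+2t_0+\frac{(1-T)^2}{t_0}.
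\end{equation}
Up to a constant in front of $|\rho_j|$, the lower envelope of this family is
\[
\mu(Z)=\min_j\big(B_j+2|\rho_j|\big).
\]

\begin{Prop}\label{envelope}
We have $\psi(Z,t)\geq\mu(Z)+t_0$ wherever $|\mu(Z)|\leq2$. For all $Z$ and $j$,
\[
\inf_t\psi(Z,t)\leq B_j(Z)+4|\rho_j(Z)|.
\]
\end{Prop}

\begin{proof}
Since $t_0+a^2/t_0\geq2|a|$ for real $a$,
\[
\psi\geq T\mu+2|1-T|+t_0\geq\mu+t_0 .
\]
For the second statement, take $t_j=1$ and let $t_l\to0$ for $l\neq0,j$. Then $\psi$ tends to $B_j+3t_0+|\rho_j|^2/t_0$. The infimum of this expression over $t_0$ is $B_j+2\sqrt3\,|\rho_j|$.
\end{proof}

\section{The external CR hypersurface}

We now replace the family \eqref{psi} by one smooth hypersurface. Marson's construction has to be modified for two reasons. All values of $t$ must be visible in every neighborhood of the origin, so we realize the parameters as ratios of small variables. Moreover, a minorant of the new defining function may depend on the new variables. We remove this dependence by means of Liouville's theorem.

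Introduce variables $\eps=(\eps_0,\dots,\eps_{J+1})\in\C^{J+2}$ and $\eta,\zeta\in\C$, and set $\chi=\eps_0\eps_1\cdots\eps_{J+1}$. Where $\chi\neq0$, put
\[
t_j=\Big|\frac{\eps_j}{\eps_{J+1}}\Big|^2\quad(0\leq j\leq J),\qquad \theta=\arg\chi,\qquad \sigma=\frac{|\eta|^2}{|\chi|^2},
\]
and define
\begin{align}
\Psi&=\psi(Z,t)+\frac{|\xi|^2\sin^2\theta}{t_0},\label{Psi}\\
\phi&=|\chi|^8\big[(1-\sigma)^2\,\Psi+\sigma(3+\sigma)\big]+(\IM\zeta)^2.\label{phi}
\end{align}
Since $\sin^2\theta=(\IM\chi)^2/|\chi|^2$, every denominator in $\Psi$ divides $|\chi|^4$. Hence $|\chi|^4\Psi$ is a polynomial, and so is
\[
\phi=\big(|\chi|^2-|\eta|^2\big)^2\,|\chi|^4\Psi+|\chi|^4|\eta|^2\big(3|\chi|^2+|\eta|^2\big)+(\IM\zeta)^2 .
\]
We have $\phi(0)=0$, $d\phi(0)=0$ and $\phi_{\zeta\bar\zeta}(0)>0$, so Proposition \ref{minorant} applies to
\[
M_\phi\subset\C^{n+n'+J+5}.
\]
On a slice $\chi=c>0$, $\eta=\zeta=0$, this is Marson's external structure for $c^8\psi$, with the parameters $\log t_j$.

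\begin{Thm}\label{external}
Let $\phi$ be given by \eqref{phi}.
\begin{enumerate}
\item[(a)] Suppose that a holomorphic germ $f(Z)$ satisfies, near $0$,
\[
|f|\leq|\xi|/4,\qquad \RE f\leq B_j+2|\rho_j|\quad(1\leq j\leq J).
\]
Then $M_\phi$ has property \textup{(Supp)}.
\item[(b)] Suppose that $M_\phi$ does not have property \textup{(Ext)}. Then there is a psh function $v(z,\xi)$ near $0$ such that
\[
v(z,0)=0,\qquad v\leq B_j+4|\rho_j|\quad(1\leq j\leq J).
\]
\end{enumerate}
\end{Thm}

\begin{proof}
(a) We show that $\RE(\chi^8f)\leq\phi$ whenever $Z$ is so small that $|f|\leq1$ and $|\mu|\leq2$. By continuity we may assume $\chi\neq0$. Put $\omega=e^{8i\theta}$. Then $|\omega-1|=2|\sin4\theta|\leq8|\sin\theta|$, and Proposition \ref{envelope} gives
\[
\RE(\omega f)\leq\mu+2|\xi||\sin\theta|\leq\mu+t_0+\frac{|\xi|^2\sin^2\theta}{t_0}\leq\Psi .
\]
Since $|(1-\sigma)^2-1|\leq\sigma(3+\sigma)$ and $|f|\leq1$, it follows that
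\[
\RE(\omega f)\leq(1-\sigma)^2\RE(\omega f)+\sigma(3+\sigma)\leq(1-\sigma)^2\Psi+\sigma(3+\sigma).
\]
Multiplying by $|\chi|^8$ proves the claim.

(b) Let $u$ be given by Proposition \ref{minorant}(iii), and let $u_1(Z,\eps)$ be its restriction to $\eta=\zeta=0$. Below, $Z$ ranges over a small polydisc $U$.

\smallskip
\emph{Step 1: two upper bounds.}
On $\eta=\zeta=0$ the function $\phi$ equals the polynomial $P=|\chi|^8\Psi$, which vanishes where $\chi=0$. Thus
\begin{equation}\label{bound1}
u_1\leq P+CP^2 .
\end{equation}
On $|\eta|=|\chi|$, $\zeta=0$, we have $\phi=4|\chi|^8$. For $\chi\neq0$, we apply the maximum principle on the disc $|\eta|\leq|\chi|$. For small $\eps$ this gives
\begin{equation}\label{bound2}
u_1\leq5|\chi|^8 .
\end{equation}
For $\chi=0$ the same inequality follows from \eqref{bound1}. In particular $u_1(Z,0)\leq0$. Since $u_1(0,0)=0$, the maximum principle yields $u_1(Z,0)\equiv0$.

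\smallskip
\emph{Step 2: rescaling.}
Both $P$ and $|\chi|^8$ are homogeneous of degree $\kappa=8(J+2)$ under $\eps\mapsto\lambda\eps$, $\lambda>0$. Set
\[
h(Z,\eps)=\Lim_{\lambda\to0}\ \lambda^{-\kappa}u_1(Z,\lambda\eps).
\]
By (P1), \eqref{bound1} and \eqref{bound2}, the function $h$ is psh on $U\times\C^{J+2}$, and
\[
h(Z,0)=0,\qquad h\leq5|\chi|^8,\qquad h\leq P .
\]

\smallskip
\emph{Step 3: elimination of the parameters.}
For $c\neq0$, the set $\{\chi=c\}\cong(\C^*)^{J+1}$ is the image of $\C^{J+1}$ under an entire map. The function $h(Z,\cdot)$ is bounded above on this set, hence constant on it by (P2). Its value there is
\[
h_1(Z,c):=h(Z,c,1,\dots,1),
\]
and $h_1$ is psh on $U\times\C$. Every $t\in(0,\infty)^{J+1}$ occurs on $\{\chi=c\}$. Therefore
\begin{equation}\label{bound3}
h_1(Z,c)\leq|c|^8\inf_t\Big(\psi(Z,t)+\frac{|\xi|^2\sin^2(\arg c)}{t_0}\Big),\qquad c\neq0 .
\end{equation}
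On the hyperplane $\eps_0=0$, the function $h(Z,\cdot)$ is nonpositive and vanishes at the origin. So it vanishes identically there, and $h_1(Z,0)=0$.

Put $v(Z)=h_1(Z,1)$. By \eqref{bound3} and Proposition \ref{envelope}, $v\leq B_j+4|\rho_j|$ for all $j$. At $\xi=0$ the same two statements give $h_1(z,0,c)\leq0$ for all $c$. Equality holds at $c=0$, hence for all $c$. Thus $v(z,0)=0$.
\end{proof}

\section{Functional equations and the extension property}

Consider a system $\E$ of $m$ equations
\begin{equation}\label{system}
\sum_{l=1}^r \ell_{jl}(x)\,\beta_l\big(\gamma_{jl}(x)\big)=g_j(x),\qquad 1\leq j\leq m,
\end{equation}
for real functions $\beta_1,\dots,\beta_r$ defined near $0\in\R^d$. Here $\ell_{jl}$ and $g_j$ are real polynomials, and $\gamma_{jl}:\R^d\to\R^d$ are polynomial maps fixing $0$.

A psh function carries less information than a holomorphic one. For this reason we also need a weaker notion of solution, in the spirit of analytic set-valued functions \cite{Slodkowski}.

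\begin{Def}
An \emph{interval solution} of $\E$ is a family of nonempty compact intervals $I_l(x)$, $1\leq l\leq r$, defined and uniformly bounded for $x$ near $0$, with the following property. For all $j$, $k$ and all $x$ near $0$, every point of $I_k(\gamma_{jk}(x))$ is the $k$-th coordinate of some
\[
b\in\prod_{l}I_l\big(\gamma_{jl}(x)\big)\qquad\text{with}\qquad\sum_l\ell_{jl}(x)\,b_l=g_j(x).
\]
\end{Def}

\begin{Rem}\label{copies}
An equation in which one unknown is evaluated at several points can be put in the form \eqref{system}. One introduces copies of the unknown and adds equations $\beta_k(x)-\beta_l(x)=0$. For an interval solution, such an equation forces $I_k=I_l$ near $0$.
\end{Rem}

We give each unknown its own set of variables, and use reality conditions to make it independent of the others. Equations with separated variables have a similar role in Artin approximation \cite{Becker}. For another use of functional equations in the geometry of real-algebraic manifolds, see \cite{Rond}.

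Let $z=(z^0,\dots,z^r)\in(\C^d)^{r+1}$ and $\xi=(\xi_0,\xi')$, where $\xi'=(\xi_1,\dots,\xi_r)$. We associate with $\E$ the following $J=1+r+m$ obstacles, in which $l$ runs from $1$ to $r$:
\begin{align*}
&(\mathrm A)&&B=0,&&\rho=\big(\RE\xi_l,\ \xi_l\IM z^l\big)_l;\\
&(\mathrm B_k)&&B=0,&&\rho=\big(\RE\xi_k,\ \xi_k\IM z^k,\ (\xi_l)_{l\neq k}\big);\\
&(\mathrm C_j)&&B=\RE\big(\xi_0g_j(z^0)\big),&&\rho=\big(\xi_l-\xi_0\ell_{jl}(z^0),\ \xi_0(z^l-\gamma_{jl}(z^0))\big)_l .
\end{align*}
Here $1\leq k\leq r$ and $1\leq j\leq m$. All these functions are real-linear in $\xi$. Let $M_\E$ be the hypersurface that Section 4 attaches to them. It lies in $\C^N$ with
\begin{equation}\label{dimension}
N=(d+1)(r+1)+r+m+6 .
\end{equation}
The coefficients of its defining polynomial are computed from those of $\E$ by polynomial formulas with rational coefficients.

\begin{Thm}\label{encoding}
Let $\E$ be a system of the form \eqref{system}.
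\begin{enumerate}
\item[(a)] If $\E$ has a real-analytic solution with $\beta_l(0)=0$ and $d\beta_l(0)=0$ for all $l$, then $M_\E$ has property \textup{(Supp)}.
\item[(b)] If $\E$ has no interval solution, then $M_\E$ has property \textup{(Ext)}.
\end{enumerate}
The same is true for $M_\E\times\C^k$, for every $k\geq0$.
\end{Thm}

The proof uses two lemmas. The first is a form of the Plancherel--P\'olya theorem on indicators \cite{PP}.

\begin{Lem}\label{convex}
Let $V$ be psh on $\C^{n'}$ and positively homogeneous of degree one. Suppose that $V(0)=0$ and $V(\xi)\leq C|\RE\xi|$. Then the restriction of $V$ to $\R^{n'}$ is finite and convex.
\end{Lem}

\begin{proof}
Finiteness follows from (P4), applied on complex lines through $0$. Let $a,b\in\R^{n'}$ and $\delta>0$, and consider
\[
g(\lambda)=V(\lambda a+ib)-(V(a)+\delta)\RE\lambda .
\]
This function is at most $C'|\RE\lambda|$, so it is nonpositive on the imaginary axis. For large real $\lambda$, upper semicontinuity gives
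\[
V(\lambda a+ib)=\lambda V(a+ib/\lambda)\leq\lambda(V(a)+\delta).
\]
Hence $g$ is bounded above on the positive real axis. By (P3), it is bounded above in both right quadrants, and then $g\leq0$ in the right half-plane. Taking $\lambda=1$ and $\delta\to0$, we obtain $V(a+ib)\leq V(a)$.

Now let $a^0,a^1\in\R^{n'}$. The subharmonic function
\[
V\big(a^0+\lambda(a^1-a^0)\big)-(1-\RE\lambda)V(a^0)-(\RE\lambda)V(a^1)
\]
is bounded above in the strip $0\leq\RE\lambda\leq1$. By the inequality just proved, it is nonpositive on the boundary of the strip. By (P3), it is nonpositive on $[0,1]$.
\end{proof}

\begin{Lem}\label{constant}
Let $\Omega\subset\C^n$ be a domain, and let $W(y,\lambda)$ be psh on $\Omega\times\C$ and positively homogeneous of degree one in $\lambda$. Suppose that $W(y,0)=0$ and $W\leq C|\RE\lambda|$. Then $W(y,1)$ and $W(y,-1)$ do not depend on $y$.
\end{Lem}

\begin{proof}
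By (P4), $W(y,\cdot)$ is finite and subadditive. It is nonpositive on the imaginary axis, and therefore invariant under imaginary translations. Thus $W=c(y)\RE\lambda$ for $\RE\lambda>0$, where $c(y)=W(y,1)$ is psh.

Let $\tilde c$ be a standard mollification of $c$. The function $\tilde c(y)\RE\lambda$ is smooth and psh for $\RE\lambda>0$, and the $\lambda\bar\lambda$ entry of its complex Hessian is zero. Hence the mixed entries $\frac12\partial\tilde c/\partial y_i$ vanish, and $\tilde c$ is locally constant. The mollifications decrease to $c$, so $c$ is constant. For $W(y,-1)$, replace $\lambda$ by $-\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{encoding}]
(a) Extend the $\beta_l$ holomorphically, and put
\[
f=\sum_{l=1}^r\xi_l\,\beta_l(z^l).
\]
Given $\delta>0$, on a small ball we have $|\beta_l|\leq\delta$, and $\beta_l$ is Lipschitz with constant $\delta$. Since $\beta_l$ is real at real points, $|\IM\beta_l(z^l)|\leq\delta|\IM z^l|$. Hence
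\[
|\xi_l\beta_l(z^l)|\leq\delta|\xi_l|,\qquad
\RE\big(\xi_l\beta_l(z^l)\big)\leq\delta|\RE\xi_l|+\delta|\xi_l\IM z^l| .
\]
The complexification of \eqref{system} gives
\[
f-\xi_0g_j(z^0)=\sum_l\big(\xi_l-\xi_0\ell_{jl}(z^0)\big)\beta_l(z^l)+\sum_l\ell_{jl}(z^0)\,\xi_0\big[\beta_l(z^l)-\beta_l(\gamma_{jl}(z^0))\big].
\]
These formulas show that, near $0$, we have $|f|\leq C\delta|\xi|$ and $\RE f\leq B+C\delta|\rho|$ for each obstacle. The constant $C$ depends only on $\E$. For small $\delta$, Theorem \ref{external}(a) applies.

(b) Suppose that (Ext) fails. We construct an interval solution. Let $v$ be given by Theorem \ref{external}(b), and put
\[
V(z,\xi)=\Lim_{\lambda\to0}\ \lambda^{-1}v(z,\lambda\xi).
\]
The obstacles are real-linear in $\xi$. So by (P1), $V$ is psh on $U\times\C^{r+1}$, for a polydisc $U$ centered at $0$. It is positively homogeneous of degree one in $\xi$, it vanishes at $\xi=0$, and $V\leq B+4|\rho|$ for each obstacle.

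Let $z\in U$ be real. Obstacle (A) gives $V(z,\xi)\leq4|\RE\xi'|$. By Lemma \ref{convex}, the restriction of $V(z,\cdot)$ to $\R^{r+1}$ is the support function of a nonempty compact convex set
\[
K_z\subset\{(b_0,b')\in\R\times\R^r:\ b_0=0,\ |b'|\leq4\}.
\]
Its projection to the $k$-th axis is $[-V(z,-e_k),V(z,e_k)]$, where $e_k$ is the $k$-th basis vector.

Next, fix $k\geq1$ and a real value of $z^k$, and let the other $z^l$ be complex. Obstacle $(\mathrm B_k)$ gives $V(z,\lambda e_k)\leq4|\RE\lambda|$. By Lemma \ref{constant}, the numbers $V(z,\pm e_k)$ depend only on $z^k$. Thus, for real $z$, the $k$-th projection of $K_z$ is an interval $I_k(z^k)\subset[-4,4]$ which depends only on $z^k$.

Finally, fix $j$ and a real $x$ near $0$, and take
\[
z=\big(x,\gamma_{j1}(x),\dots,\gamma_{jr}(x)\big),\qquad a=\big(1,\ell_{j1}(x),\dots,\ell_{jr}(x)\big).
\]
The map $\rho$ of $(\mathrm C_j)$ vanishes at $(z,\pm a)$, so $V(z,\pm a)\leq\pm g_j(x)$. Hence every $b\in K_z$ satisfies $\sum_l\ell_{jl}(x)b_l=g_j(x)$. The projections of $K_z$ are the intervals $I_l(\gamma_{jl}(x))$. Therefore the $I_l$ form an interval solution.

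The product $M_\E\times\C^k$ is obtained by adjoining to $z$ coordinates on which the obstacles do not depend. The proof of (a) is unchanged, and in (b) we set the new coordinates equal to zero in $v$.
\end{proof}

\section{Applications to small divisors and to undecidability}

\subsection{Small divisors}
We apply Theorem \ref{encoding} to the classical cohomological equation over a rotation.

\begin{proof}[Proof of Theorem \ref{main1}]
For $|q|=1$, consider the following equation for a real function $F$ of $y\in\C=\R^2$:
\begin{equation}\label{rotation}
F(qy)-F(y)=\RE\frac{y^2}{1-y}=\RE\sum_{j\geq2}y^j .
\end{equation}
Multiply it by $|1-y|^2$ and apply Remark \ref{copies}. We obtain a system $\E_q$ of the form \eqref{system} with $d=r=m=2$, whose coefficients are polynomials in $\RE q$ and $\IM q$. By \eqref{dimension}, $M_{\E_q}\subset\C^{19}$. Define $\phi_q$ by $M_{\phi_q}=M_{\E_q}\times\C^{N-19}$.

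Suppose that \eqref{liouville} fails. Then $|q^j-1|\geq c^j$ for some $c>0$ and all $j\geq1$. So
\[
F=\RE\sum_{j\geq2}\frac{y^j}{q^j-1}
\]
is a real-analytic solution which vanishes to second order at $0$. By Theorem \ref{encoding}(a), $M_{\phi_q}$ has property (Supp).

Conversely, suppose that $\E_q$ has an interval solution $I$. Then
\[
I(qy)=I(y)+\RE\sum_{j\geq2}y^j
\]
near $0$. Iterate this identity on a small circle $|y|=\delta$. Since $I$ is uniformly bounded, there is a constant $C$ with
\[
\Big|\RE\sum_{j\geq2}y^j\sum_{k=0}^{n-1}q^{jk}\Big|\leq C\qquad(|y|=\delta,\ n\geq1).
\]
Taking Fourier coefficients, we get $\big|\sum_{k<n}q^{jk}\big|\leq2C\delta^{-j}$ for all $j\geq2$ and $n\geq1$. In particular $q^j\neq1$. Choose $n$ with $|q^{jn}-1|\geq1$. Then $|q^j-1|\geq\delta^j/(2C)$ for all $j\geq2$, and also $q\neq1$. Hence \eqref{liouville} fails.

So if \eqref{liouville} holds, there is no interval solution, and $M_{\phi_q}$ has property (Ext) by Theorem \ref{encoding}(b). Proposition \ref{minorant} completes the proof.
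\end{proof}

\begin{proof}[Proof of Corollary \ref{nofinite}]
The set of points of the unit circle satisfying \eqref{liouville} is
\[
S=\bigcap_{n\geq2}\ \bigcup_{j\geq1}\big\{q:\ |q^j-1|<n^{-j}\big\}.
\]
It is a $G_\delta$ set containing all roots of unity, so it is dense and, by Baire's theorem, uncountable. The $n$-th union has measure $O(1/n)$, so $S$ has measure zero. Thus $S$ and its complement are both uncountable and have empty interior.

A semialgebraic subset of the circle with empty interior is finite. Hence neither $S$ nor its complement is a countable union of semialgebraic sets. Now take $D$ at least as large as the degrees of all $\phi_q$. Preimages of semialgebraic sets under $q\mapsto\phi_q$ are semialgebraic, and the corollary follows from Theorem \ref{main1}.
\end{proof}

\subsection{Undecidability}
We use Post's correspondence problem. An instance consists of seven pairs of words $(u_i,v_i)$, $1\leq i\leq7$, over the alphabet $\{1,2\}$. A \emph{match} is a nonempty sequence $\omega=(i_1,\dots,i_n)$ such that
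\[
u_{i_1}\cdots u_{i_n}=v_{i_1}\cdots v_{i_n}.
\]
By a theorem of Matiyasevich and S\'enizergues \cite{MS}, no algorithm decides whether an instance has a match.

We translate this problem into the existence of a resonant term in a power series. Undecidability through resonances appears in the work of Denef and Lipshitz \cite{DL} on differential equations. The coding of words by integers follows Paterson \cite{Paterson}.

\begin{proof}[Proof of Theorem \ref{main2}]
For a word $u=a_0a_1\cdots a_{k-1}$, put $|u|=k$ and $[u]=\sum a_i3^i$. The map $u\mapsto[u]$ is injective, and $[uu']=[u]+3^{|u|}[u']$. For $\omega=(i_1,\dots,i_n)$ and $y\in\C^3$, set
\[
a(\omega)=[u_{i_1}\cdots u_{i_n}],\qquad b(\omega)=[v_{i_1}\cdots v_{i_n}],\qquad
y^\omega=y_1^{a(\omega)}y_2^{b(\omega)}y_3^{2n}.
\]
Thus $\omega$ is a match exactly when $a(\omega)=b(\omega)$.

The series $G(y)=\sum_\omega y^\omega$, taken over nonempty sequences, converges absolutely and uniformly on the polydisc $\{\max|y_l|\leq1/6\}$. Separating the first index of $\omega$, we find
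\begin{equation}\label{mahler}
G(y)=\sum_{i=1}^7c_i(y)\big(1+G(\gamma_i(y))\big),
\end{equation}
where
\[
c_i(y)=y_1^{[u_i]}y_2^{[v_i]}y_3^2,\qquad \gamma_i(y)=\big(y_1^{3^{|u_i|}},\,y_2^{3^{|v_i|}},\,y_3\big).
\]
Let $q=(3+4i)/5$ and $R(y)=(qy_1,\bar qy_2,y_3)$, and consider also the equation
\begin{equation}\label{test}
F(R(y))-F(y)=\RE G(y).
\end{equation}

Regard the real and imaginary parts of \eqref{mahler}, together with \eqref{test}, as three equations for three unknown real functions $G_1=\RE G$, $G_2=\IM G$ and $F$ on $\C^3=\R^6$. We take eight copies of each of $G_1$, $G_2$ and two copies of $F$, as in Remark \ref{copies}. This gives a system $\E$ with rational coefficients and with $d=6$, $r=18$ and $m=3+15=18$. By \eqref{dimension}, $M_\E\subset\C^{175}$. Its defining polynomial has rational coefficients and can be computed from the instance. It suffices to prove that $M_\E\times\C^{N-175}$ is hypocomplex at $0$ if and only if there is a match.

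\smallskip
\emph{Suppose that there is no match.}
The number $q$ is not an algebraic integer, so it is not a root of unity. For $j\geq1$, the Gaussian integer $(3+4i)^j-5^j$ is therefore nonzero. Hence $|q^j-1|\geq5^{-|j|}$ for all integers $j\neq0$. It follows that the series
\[
F=\RE\sum_\omega\frac{y^\omega}{q^{a(\omega)-b(\omega)}-1}
\]
converges on $\{\max|y_l|\leq1/6\}$. It solves \eqref{test}. Both $F$ and $G$ are real-analytic and vanish to second order at $0$. So the hypersurface has property (Supp), by Theorem \ref{encoding}(a).

\smallskip
\emph{Suppose that there is a match.}
Assume that $\E$ has an interval solution $(I_1,I_2,I_F)$. We work on a small polydisc $\Delta=\{\max|y_l|\leq\delta\}$, with $\delta\leq1/6$. The maps $R$ and $\gamma_i$ send $\Delta$ into itself.

Let $\Theta$ be the supremum of $|p-G_\nu(y)|$ over $y\in\Delta$, $\nu\in\{1,2\}$ and $p\in I_\nu(y)$. Here $G_\nu$ denotes the real or imaginary part of the series $G$. The number $\Theta$ is finite. Subtracting \eqref{mahler} from the relations satisfied by the interval solution, we get
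\[
\Theta\leq2\sum_{i=1}^7\sup_\Delta|c_i|\cdot\Theta\leq14\,\delta^2\,\Theta .
\]
Hence $\Theta=0$, and $I_1(y)=\{\RE G(y)\}$.

Equation \eqref{test} now gives $I_F(R(y))=I_F(y)+\RE G(y)$. So the sums $\sum_{k<n}\RE G(R^k(y))$ are bounded independently of $n$. On the other hand, at $y=(\delta,\delta,\delta)$, dominated convergence gives
\[
\frac1n\sum_{k<n}G(R^k(y))\longrightarrow\sum_{a(\omega)=b(\omega)}y^\omega>0 .
\]
This is a contradiction. So there is no interval solution, and the hypersurface has property (Ext), by Theorem \ref{encoding}(b).

\smallskip
By Proposition \ref{minorant}, an algorithm deciding hypocomplexity would decide Post's correspondence problem.
\end{proof}

In both proofs, every hypersurface was shown to have either property (Ext) or property (Supp). This justifies Remark \ref{variants}.

\end{document}
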